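\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Seifert fillings on large hyperbolic $3$-manifolds]
{Seifert fibered Dehn fillings on large hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a hyperbolic $3$-manifold bounded by one torus, and suppose that $M$ is not a rational homology solid torus.
We prove that any two Seifert fibered Dehn fillings of $M$ are at distance at most $2$, and that this bound is attained.
If two small Seifert fibered fillings are at distance $2$, then their base orbifolds are $S^2(n,n,n)$ and $S^2(2,n,2n)$ for an odd integer $n\ge 5$, and every such $n$ occurs.
The bound comes from a statement on mapping classes: two periodic classes of a closed surface never differ by the $k$-th power of a Dehn twist with $|k|\ge 3$.
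\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Throughout, $3$-manifolds are compact, connected and orientable.
Let $M$ be a hyperbolic $3$-manifold whose boundary is a torus.
For a slope $\alpha$ on $\partial M$ we write $M(\alpha)$ for the Dehn filling along $\alpha$, and $\Delta(\alpha,\beta)$ denotes the geometric intersection number, or \textit{distance}, of two slopes.
The slope $\alpha$ is \textit{exceptional\/} if $M(\alpha)$ is not hyperbolic.
We call it a \textit{Seifert slope\/} if $M(\alpha)$ is Seifert fibered, and a \textit{small Seifert slope\/} if the base orbifold is a sphere with at most three cone points.
Two exceptional slopes are at distance at most $8$ by Lackenby and Meyerhoff \cite{LM}.
Two small Seifert slopes can be at distance $6$, as the slopes $\pm 3$ of the figure eight knot show.

Wu \cite{W} found that such bounds drop for the manifolds which he called \textit{large}.
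For a single boundary torus this means $H_2(M)\ne 0$, that is, $M$ is not a $\mathbb{Q}$-homology solid torus.
The optimal bounds for fillings of large manifolds containing an essential sphere, disk, annulus or torus were surveyed by Gordon \cite{Go}, and the last of them was determined by Teragaito \cite{T}.
Gordon and Wu \cite[Theorem 22.3]{GW} then showed that the Whitehead link exterior is the only large manifold with toroidal slopes at distance at least $4$.
These results do not cover small Seifert fillings, which need not contain any of these four surfaces.
The closest earlier work is that of Boyer, Gordon and Zhang \cite{BGZ}.
By sharpening a theorem of Fathi \cite{F} on Dehn twists, they proved that any two exceptional slopes on a large manifold with one boundary torus are at distance at most $5$.

We determine the optimal bound for two Seifert slopes, and the small Seifert base orbifolds at which it is attained.

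\begin{theorem}\label{thm:main}
Let $M$ be a large hyperbolic $3$-manifold whose boundary is a single torus.
If $\alpha$ and $\beta$ are Seifert slopes on $\partial M$, then $\Delta(\alpha,\beta)\le 2$.
Moreover, if both are small Seifert slopes and $\Delta(\alpha,\beta)=2$, then the base orbifolds of $M(\alpha)$ and $M(\beta)$ are $S^2(n,n,n)$ and $S^2(2,n,2n)$, in some order, for an odd integer $n\ge 5$.
\end{theorem}

Every odd $n\ge 5$ is realized; see Proposition \ref{pro:example}.

\begin{corollary}\label{cor:four}
A large hyperbolic $3$-manifold whose boundary is a single torus has at most four Seifert slopes.
\end{corollary}

The bound in Theorem \ref{thm:main} is a consequence of the next result, in which $T_\gamma$ is the Dehn twist along $\gamma$.

\begin{theorem}\label{thm:twist}
Let $F$ be a closed orientable surface of genus at least two, $\gamma$ an essential simple closed curve on $F$, and $k\ne 0$ an integer.
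If the mapping classes $f$ and $T_\gamma^kf$ both have finite order, then $\gamma$ is non-separating and $|k|\le 2$.
\end{theorem}

Table \ref{table:large} collects the bounds for one boundary torus.
Here $\mathit{SF}$ stands for a Seifert fibered filling and $T$ for a toroidal one.

\begin{table}[ht]
\renewcommand\arraystretch{1.5}
\noindent\[
\begin{array}{|c||c|c|}
\hline
\Delta & \mathit{SF} & T \\
\hline\hline
\mathit{SF} & 2 \ \text{(optimal)} & \le 5 \ \text{\cite{BGZ}} \\
\hline
T & & \le 3 \ \text{\cite{GW}} \\
\hline
\end{array}
\]
\caption{Bounds for large manifolds with one boundary torus}\label{table:large}
\end{table}

This falls short of a complete answer for large manifolds, and it is a result of limited scope.
We settle one entry of the table.
We do not find the optimal bound between a Seifert slope and a toroidal slope, and the method says nothing about $\mathbb{Q}$-homology solid tori such as knot exteriors in $S^3$.

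Here is an outline of the argument.
In Section \ref{sec:pre}, theorems of Gabai, Scharlemann--Thompson and Ni show that two Seifert fillings at distance at least two are surface bundles whose monodromies differ by a power of a Dehn twist $T_\gamma$.
A reduction of this kind also underlies \cite{BGZ}.
When $\gamma$ is non-separating (Section \ref{sec:nonsep}), we compare the characteristic polynomials of the two monodromies.
After cancelling common factors, they are coprime, squarefree, and congruent modulo $k$, and a valuation estimate forces $|k|\le 2$.
The estimate is modelled on the lemma of Minkowski and Serre \cite{Se}.
Pairs of matrices that differ in rank one are familiar from hypergeometric groups \cite{BH}.
When $\gamma$ is separating (Section \ref{sec:sep}), homology gives no information, and we apply a theorem of Smith on Lefschetz fibrations.
Section \ref{sec:two} treats $|k|=2$, Section \ref{sec:ex} gives the examples, and the results above are deduced in Section \ref{sec:proofs}.

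Homology is taken with integer coefficients.

\section{Preliminaries}\label{sec:pre}

Let $M$ be a large hyperbolic $3$-manifold whose boundary is a torus.
Choose a closed surface minimizing the Thurston norm in a non-zero class of $H_2(M)$, and let $S$ be a component that is not null-homologous.
Then $S$ is norm-minimizing.
It is non-separating, because a separating surface bounds the side which misses $\partial M$.
Its genus is at least two, because $M$ is irreducible and atoroidal.

We use the following known results.
In (2) and (3), $F$ is a closed orientable surface of genus at least two, $K$ is a knot in $F\times I$ with meridian $\mu$, and $N$ is obtained by surgery on $K$ along a slope $\beta\ne\mu$.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(1)] The surface $S$ is incompressible in $M(\alpha)$ for all slopes $\alpha$ with at most one exception.
\item[(2)] If a component of $F\times\partial I$ compresses in $N$, then an annulus joins $K$ to an essential simple closed curve in that component, and $\beta$ is the slope of the annulus. In particular $\Delta(\mu,\beta)=1$.
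\item[(3)] If $N$ is homeomorphic to $F\times I$, then $K$ is isotopic to a knot whose projection to $F$ has at most one crossing. If one crossing is needed, then $\beta$ is the blackboard framing, so $\Delta(\mu,\beta)=1$. If there is no crossing, then $\beta$ is a slope $1/k$ with respect to the surface framing.
\end{itemize}
\end{lemma}

\begin{proof}
(1) follows from \cite[Corollary 2.4]{Ga}, (2) is the main theorem of \cite{ST}, and (3) is \cite[Theorem 1.1]{N}.
\end{proof}

\begin{lemma}\label{lem:horizontal}
Suppose that $M(\alpha)$ is Seifert fibered and that $S$ is incompressible in $M(\alpha)$.
Then $M(\alpha)$ fibers over the circle with fiber $S$, the monodromy $f$ has finite order, and the base orbifold of $M(\alpha)$ is $S/\langle f\rangle$.
\end{lemma}

\begin{proof}
Since $S$ has genus at least two, it is isotopic to a horizontal surface \cite[Theorem VI.34]{J}.
Cutting along it gives an $I$-bundle, which is a product because $S$ is non-separating.
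The monodromy is the first return map along the Seifert fibers.
It has finite order, and its orbit space is the base orbifold.
\end{proof}

\begin{proposition}\label{pro:reduce}
Let $\alpha$ and $\beta$ be Seifert slopes with $\Delta(\alpha,\beta)\ge 2$.
Then there are an essential simple closed curve $\gamma$ on $S$ and an integer $k$ with $|k|=\Delta(\alpha,\beta)$ such that $M(\alpha)$ and $M(\beta)$ are $S$-bundles with monodromies $f$ and $T_\gamma^kf$, both of finite order.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:known}(1) we may assume that $S$ is incompressible in $M(\alpha)$.
By Lemma \ref{lem:horizontal}, cutting $M(\alpha)$ along $S$ gives $S\times I$, and the monodromy $f$ has finite order.
The core $K$ of the attached solid torus is a knot in $S\times I$ with meridian $\alpha$.
It does not lie in a ball, since $M$ is irreducible.
Surgery on $K$ along $\beta$ gives the manifold $N$ obtained by cutting $M(\beta)$ along $S$.

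Since $\Delta(\alpha,\beta)\ge 2$, Lemma \ref{lem:known}(2) shows that $S$ is incompressible in $M(\beta)$.
By Lemma \ref{lem:horizontal} again, $N$ is a product and the monodromy of $M(\beta)$ has finite order.
By Lemma \ref{lem:known}(3), $K$ is isotopic to a level curve $\gamma\times\{1/2\}$, and $\beta$ is a slope $1/k$ with $|k|=\Delta(\alpha,\beta)$.
The curve $\gamma$ is essential because $K$ does not lie in a ball.
Such a surgery composes the monodromy with $T_\gamma^{\pm k}$.
\end{proof}

In Sections \ref{sec:nonsep}, \ref{sec:sep} and \ref{sec:two}, $F$ is a closed orientable surface of genus $g\ge 2$, $\gamma$ is an essential simple closed curve, $k\ne 0$, and both $f$ and $h=T_\gamma^kf$ have finite order.
Fix $N\ge 1$ with $f^N=h^N=1$, and put $\gamma_i=f^i(\gamma)$.
Since $f^iT_\gamma f^{-i}=T_{\gamma_i}$, expanding $h^N$ gives
\begin{equation}\label{eq:relation}
T_{\gamma_0}^kT_{\gamma_1}^k\cdots T_{\gamma_{N-1}}^k=1.
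\end{equation}

\section{The case where $\gamma$ is non-separating}\label{sec:nonsep}

Let $A$ and $B$ be the automorphisms of $H_1(F)$ induced by $f$ and $h$, and put
\[
P(t)=\det(t-A),\qquad Q(t)=\det(t-B).
\]
Let $a=[\gamma]$, which is non-zero in this section.
Choose the sign of the intersection form so that $T_\gamma$ acts by $x\mapsto x+\langle x,a\rangle a$.
Write $Q/P=q/p$, where $p,q\in\mathbb{Z}[t]$ are monic and coprime.

\begin{lemma}\label{lem:series}
As power series in $t^{-1}$,
\begin{equation}\label{eq:series}
\frac{Q(t)}{P(t)}=1-k\sum_{i\ge 1}\langle A^ia,a\rangle\, t^{-i}.
\end{equation}
Furthermore, $P\equiv Q\pmod{k}$, $p\equiv q\pmod{k}$, and $pq$ divides $t^N-1$.
\end{lemma}

\begin{proof}
We have $Bx=Ax+k\langle Ax,a\rangle a$, so $B-A$ has rank one.
Hence
\[
\det(t-B)=\det(t-A)\bigl(1-k\langle A(t-A)^{-1}a,a\rangle\bigr).
\]
Substituting $(t-A)^{-1}=\sum_{i\ge 0}A^it^{-i-1}$ gives (\ref{eq:series}).
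Multiplying (\ref{eq:series}) by $P$ or by $p$ shows that every coefficient of $Q-P$ and of $q-p$ is divisible by $k$.

The sequence $\langle A^ia,a\rangle$ has period $N$.
Thus $(t^N-1)Q/P$ is a polynomial, and $p$ divides $t^N-1$.
Since $f=T_\gamma^{-k}h$, we may exchange $f$ and $h$, and so $q$ divides $t^N-1$ as well.
As $p$ and $q$ are coprime, so does their product.
\end{proof}

\begin{lemma}\label{lem:distinct}
$P\ne Q$.
\end{lemma}

\begin{proof}
Assume $P=Q$, and put $a_i=A^ia=[\gamma_i]$.
By (\ref{eq:series}), $\langle a_i,a_0\rangle=0$ for all $i\ge 1$, so $\langle a_i,a_j\rangle=0$ for all $i$ and $j$.
Therefore the left side of (\ref{eq:relation}) acts on $H_1(F)$ by
\[
x\longmapsto x+k\sum_{i=0}^{N-1}\langle x,a_i\rangle a_i.
\]
This map is the identity, so the sum vanishes for every $x$.
Pairing it with $x$ gives $\sum_i\langle x,a_i\rangle^2=0$.
Hence $\langle x,a\rangle=0$ for every $x$, and $a=0$, a contradiction.
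\end{proof}

The bound on $k$ comes from the following arithmetic lemma.

\begin{lemma}\label{lem:cyclotomic}
Let $p,q\in\mathbb{Z}[t]$ be monic polynomials such that $pq$ divides $t^N-1$.
If $p\equiv q\pmod{k}$ with $|k|\ge 3$, then $p=q=1$.
\end{lemma}

\begin{proof}
If $k$ has an odd prime factor, let $\ell$ be one.
Otherwise $4$ divides $k$, and we let $\ell=2$.
Fix an extension $v$ of the $\ell$-adic valuation to the algebraic numbers, with $v(\ell)=1$.
In both cases
\begin{equation}\label{eq:vk}
v(k)>\frac{1}{\ell-1}.
\end{equation}
Recall that if $\eta\ne 1$ is a root of unity, then $v(1-\eta)=1/(\ell^{j-1}(\ell-1))$ when $\eta$ has order $\ell^j$, and $v(1-\eta)=0$ when the order of $\eta$ is not a power of $\ell$.

Assume $pq\ne 1$.
Among the roots of $pq$, choose $\zeta$ of order $\ell^jd$, where $\ell\nmid d$, with $j$ as large as possible.
By symmetry we may assume $p(\zeta)=0$.
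Then $q(\zeta)=q(\zeta)-p(\zeta)$ lies in $k\mathbb{Z}[\zeta]$, so $v(q(\zeta))\ge v(k)$.

On the other hand, $q(\zeta)=\prod_\xi(\zeta-\xi)$, where $\xi$ runs over the roots of $q$.
These roots are distinct, and different from $\zeta$.
Suppose $v(\zeta-\xi)>0$.
Then the order of $\xi/\zeta$ is a power of $\ell$, so $\xi$ has order $\ell^id$ for some $i\le j$.
If $i=j$, then $\xi$ is a Galois conjugate of $\zeta$, and hence a root of $p$.
This is impossible, since $pq$ is squarefree.
Thus $i<j$, and $\xi/\zeta$ has order exactly $\ell^j$.

If $j=0$, there is no such $\xi$, and $v(q(\zeta))=0$.
Let $j\ge 1$.
Each such $\xi$ is the product of the prime-to-$\ell$ part of $\zeta$ and an $\ell^{j-1}$-th root of unity, so there are at most $\ell^{j-1}$ of them.
Hence
\[
v(q(\zeta))\le \ell^{j-1}\cdot\frac{1}{\ell^{j-1}(\ell-1)}=\frac{1}{\ell-1}.
\]
In either case we contradict (\ref{eq:vk}).
\end{proof}

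\begin{proposition}\label{pro:nonsep}
If $\gamma$ is non-separating, then $|k|\le 2$.
\end{proposition}

\begin{proof}
If $|k|\ge 3$, then $p=q=1$ by Lemmas \ref{lem:series} and \ref{lem:cyclotomic}.
Thus $P=Q$, which contradicts Lemma \ref{lem:distinct}.
\end{proof}

\section{The case where $\gamma$ is separating}\label{sec:sep}

Smith \cite{Sm} proved that no Lefschetz fibration over the sphere, with at least one singular fiber and with essential vanishing cycles, has its monodromy group in the Torelli group.
In terms of mapping classes, this reads as follows.

\begin{lemma}\label{lem:smith}
On a closed orientable surface of genus at least two, a non-empty product of right-handed Dehn twists along essential separating curves is never the identity.
\end{lemma}

\begin{proposition}\label{pro:sep}
The curve $\gamma$ cannot be separating.
\end{proposition}

\begin{proof}
If $\gamma$ is separating, then so is every $\gamma_i$.
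All the twists in (\ref{eq:relation}) have the same handedness.
Hence this relation, or its inverse, contradicts Lemma \ref{lem:smith}.
\end{proof}

\section{The case where $|k|=2$}\label{sec:two}

We first recall how the characteristic polynomial of a periodic map depends on its quotient orbifold.

\begin{lemma}\label{lem:charpoly}
Let $f$ be an orientation-preserving homeomorphism of $F$ of order $n$.
Suppose that $F/\langle f\rangle$ has genus $g'$ and $r$ cone points, of orders $n/n_1,\dots,n/n_r$.
\begin{itemize}
\item[(1)] The characteristic polynomial of $f$ on $H_1(F)$ is
\[
P(t)=\frac{(t-1)^2(t^n-1)^{2g'-2+r}}{\prod_{i=1}^r(t^{n_i}-1)}.
\]
\item[(2)] If $P$ is squarefree, then $g'=0$ and $r=3$.
\item[(3)] If $g'=0$ and $r=3$, then $n_1,n_2,n_3$ are pairwise coprime proper divisors of $n$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Lift a cell decomposition of the quotient which has the cone points among its vertices.
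The $i$-th cone point gives an orbit of $n_i$ vertices, and every other cell gives a free orbit.
The alternating product of characteristic polynomials is the same on chains as on homology, so
\[
\frac{(t-1)^2}{P(t)}=(t^n-1)^{2-2g'-r}\prod_{i=1}^r(t^{n_i}-1).
\]

(2) The root $1$ has multiplicity $2g'$, so $g'=0$ and $n>1$.
A primitive $n$-th root of unity then has multiplicity $r-2$, so $r\le 3$.
Also $r\ge 3$, because $g\ge 2$.

(3) The loops around the cone points map to three elements which generate $\mathbb{Z}/n$ and have sum zero.
Hence any two of them generate.
The $i$-th element generates the subgroup of index $n_i$.
\end{proof}

Call $(n;n_1,n_2,n_3)$ a \textit{type\/} if the $n_i$ are pairwise coprime proper divisors of $n$.
The order of the $n_i$ is irrelevant.
The polynomial of a type is the one in Lemma \ref{lem:charpoly}(1), with $g'=0$ and $r=3$.

\begin{lemma}\label{lem:types}
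If two distinct types have polynomials which are congruent modulo $2$, then they are $(n;1,1,1)$ and $(2n;n,2,1)$ for an odd integer $n$.
\end{lemma}

\begin{proof}
Write a positive integer as $m=[m]m'$, with $[m]$ a power of $2$ and $m'$ odd.
Modulo $2$ we have $t^m-1\equiv(t^{m'}-1)^{[m]}$.
The polynomials $t^d-1$ with $d$ odd are multiplicatively independent over $\mathbb{F}_2$, as one sees by considering a primitive $d$-th root of unity for the largest $d$ involved.
Hence the polynomial of a type, taken modulo $2$, determines the formal sum
\[
D=[n]\,e_{n'}-\sum_{i=1}^3[n_i]\,e_{n_i'}
\]
in the free abelian group on symbols $e_1,e_3,e_5,\dots$.

If $n'>1$, then at most one $n_i'$ equals $n'$, and for that one $[n_i]<[n]$.
So the coefficient of $e_{n'}$ is positive, and no larger index occurs.
If $n'=1$, then only $e_1$ occurs.
Thus $D$ determines $n'$.
We shall also use that a positive difference of two powers of $2$ determines both of them.

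If $n'=1$, the type is $(n;n_1,1,1)$ and $D=(n-n_1-2)e_1$, which determines it.

Let $n'>1$.
Say that a type is of the \textit{first kind\/} if no $n_i'$ equals $n'$, and of the \textit{second kind\/} otherwise.
For the first kind, $D$ determines $[n]$, and hence $n$.
The $n_i$ with $n_i'>1$ have distinct odd parts, so they can be read from $D$.
The remaining $n_i$ are powers of $2$, at most one of them exceeds $1$, and their number and their sum are known.
So two types of the first kind with the same $D$ coincide.

For the second kind we may assume $n_1'=n'$, so that $n_2'=n_3'=1$ and
\[
D=([n]-[n_1])\,e_{n'}-(n_2+n_3)\,e_1.
\]
The first coefficient determines $n$ and $n_1$.
The second determines $n_2$ and $n_3$, since one of them is $1$.
So two types of the second kind with the same $D$ also coincide.

Finally, let $(n;n_1,n_2,n_3)$ be of the first kind and $(m;m_1,m_2,m_3)$ of the second, with $m_1'=m'=n'$ and the same $D$.
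Then $[n]=[m]-[m_1]$, which gives $[m_1]=[n]$ and $[m]=2[n]$.
The other coefficients show that every $n_i'$ is $1$ and that
\[
m_2+m_3=n_1+n_2+n_3\ge 3.
\]
Hence one of $m_2,m_3$ is even, and so $m_1$ is odd.
Therefore $n$ is odd, $n_1=n_2=n_3=1$, $m=2n$, $m_1=n$ and $\{m_2,m_3\}=\{1,2\}$.
\end{proof}

\begin{proposition}\label{pro:two}
Suppose that $|k|=2$ and that both $F/\langle f\rangle$ and $F/\langle h\rangle$ are spheres with three cone points.
Then these orbifolds are $S^2(n,n,n)$ and $S^2(2,n,2n)$, in some order, where $n=2g+1$.
\end{proposition}

\begin{proof}
By Proposition \ref{pro:sep}, $\gamma$ is non-separating.
By Lemmas \ref{lem:series} and \ref{lem:distinct}, $P$ and $Q$ are distinct and congruent modulo $2$.
So $f$ and $h$ have distinct types, and Lemma \ref{lem:types} gives the two orbifolds.
The polynomial of $(n;1,1,1)$ has degree $n-1$, so $n=2g+1$.
\end{proof}

\section{Examples}\label{sec:ex}

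\begin{proposition}\label{pro:example}
For every odd $n\ge 5$, there is a large hyperbolic $3$-manifold with a single torus boundary and two small Seifert slopes at distance $2$, whose base orbifolds are $S^2(n,n,n)$ and $S^2(2,n,2n)$.
\end{proposition}

\begin{proof}
Let $n=2g+1$, and let $c_1,\dots,c_n$ be a chain of curves on the closed surface $F$ of genus $g$.
Write $T_i=T_{c_i}$, and put $\gamma=c_1$ and
\[
f_j=T_1^jT_2T_3\cdots T_n\qquad(j\in\mathbb{Z}).
\]
Let $Y_j$ be the mapping torus of $f_j$, and let $M$ be the exterior in $Y_1$ of a copy of $\gamma$ in a fiber.
The $Y_j$ are fillings of $M$ along slopes $\alpha_j$ with $\Delta(\alpha_i,\alpha_j)=|i-j|$, and in each $Y_j$ the core is a copy of $\gamma$ in a fiber.
Another fiber is a closed non-separating surface in $M$, so $M$ is large.

We check that $M$ is hyperbolic.
The braid relations give $f_1(c_i)=c_{i+1}$ for $i<n$, so the $f_1$-orbit of $\gamma$ fills $F$.
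In this situation Fathi's theorem \cite{F} says that $f_j=T_\gamma^{j-1}f_1$ is pseudo-Anosov for all but at most seven values of $j$.
Thus almost all $Y_j$ are hyperbolic, and $M$ is not Seifert fibered.
It is irreducible, since $Y_1$ is irreducible and $\gamma$ is not null-homotopic.
Suppose that $M$ contains an essential torus.
This torus compresses in almost all $Y_j$, and in particular in two of them at distance at least two.
By \cite[Theorem 2.0.1]{CGLS}, it cobounds a cable space with $\partial M$.
In a hyperbolic $Y_j$ the filled cable space is then a solid torus, in which $\gamma$ winds at least twice.
So $\gamma$ is a proper power in $\pi_1(Y_j)$.
A root of $\gamma$ maps to zero under $\pi_1(Y_j)\to\mathbb{Z}$, and hence lies in $\pi_1(F)$.
But an essential simple closed curve is not a proper power in $\pi_1(F)$.
Thus $M$ is atoroidal, and it is hyperbolic by Thurston's theorem.

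The chain relations \cite[Section 4.4.1]{FM} give $f_0^{2n}=1$ and $f_2^{\,n}=1$ on the closed surface.
Hence $Y_0$ and $Y_2$ are Seifert fibered.
The class $f_0$ is the capped monodromy of the $(2,n)$-torus knot, so its characteristic polynomial is $(t^n+1)/(t+1)$.
This polynomial is squarefree modulo $2$.
By Lemma \ref{lem:series}, the characteristic polynomial of $f_2$ has the same reduction, so both are squarefree.
By Lemma \ref{lem:charpoly}(2), both base orbifolds are spheres with three cone points, and Proposition \ref{pro:two} identifies them.
\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
The curve $\gamma$ is non-separating by Proposition \ref{pro:sep}, and then $|k|\le 2$ by Proposition \ref{pro:nonsep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\Delta(\alpha,\beta)\ge 2$.
By Proposition \ref{pro:reduce}, $M(\alpha)$ and $M(\beta)$ are bundles with a fiber $S$ of genus $g\ge 2$ and with monodromies $f$ and $h=T_\gamma^kf$ of finite order, where $|k|=\Delta(\alpha,\beta)$.
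Theorem \ref{thm:twist} gives $\Delta(\alpha,\beta)=2$.

By Lemma \ref{lem:horizontal}, the base orbifolds are $S/\langle f\rangle$ and $S/\langle h\rangle$.
They are hyperbolic, so if both slopes are small Seifert slopes, then each is a sphere with exactly three cone points.
Proposition \ref{pro:two} now applies, and $n=2g+1\ge 5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
Reduction modulo $3$ sends each slope to one of the four lines in $H_1(\partial M)\otimes\mathbb{F}_3$.
The distance between two slopes with the same image is divisible by $3$.
By Theorem \ref{thm:main}, distinct Seifert slopes therefore have distinct images.
\end{proof}

\end{document}
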